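\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\bA}{{\bf A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
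\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Hironaka resolution with prescribed singularities]{Hironaka resolution with prescribed singularities in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hironaka's resolution leaves the smooth points untouched and produces only smooth points. We determine which other singularities can play this role, once roots of exceptional divisors are allowed. An open class of singularities is preserved by a functorial resolution, equisingular along its exceptional divisor, if and only if each of its members is, up to a smooth factor, a weighted cone with a reductive group of graded automorphisms and no vector fields of negative degree. This covers monomial ideals, hyperplane arrangements, toric and quotient singularities, and weighted homogeneous isolated hypersurface singularities. In the embedded case all centers are smooth.
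\end{abstract}
\maketitle

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}
In this paper we extend canonical resolution of singularities from the class of smooth points to the largest class for which it can hold. Hironaka's theorem \cite{Hir}, in the canonical form given to it by Villamayor \cite{Vi}, Bierstone-Milman \cite{BM97} and W{\l}odarczyk \cite{Wl05}, does not alter the smooth locus $U$, and the variety it produces looks like $U$ at every point. One often wants the same conclusion for a larger open set $U$, whose singularities are part of the problem at hand and should be kept.

This is known when $U$ has simple normal crossings (see Szab\'o \cite{Sz}, and also \cite{BM12}, \cite{BVP}, \cite{Te18}) and when $U$ is a toroidal embedding (W{\l}odarczyk \cite{Wl22}). For normal crossings it fails, as the Whitney umbrella shows (see Koll\'ar \cite{Ko}, and \cite{BM12}, \cite{BBR} for the singularities that must be added). It becomes true for normal crossings if Deligne-Mumford stacks are admitted. This was recently shown by Belotto da Silva-Bierstone \cite{BB}, W{\l}odarczyk \cite{Wl26} and Abramovich-Temkin \cite{AT}, and these are the results closest to ours. They use the weighted algorithm of \cite{ATW}, \cite{McQ} and rely on the good behavior of normal crossings inside the level sets of its invariant, which \cite{AT} isolates as a general principle. Most classes do not behave in this way. The surface $xy(x+ty)=0$ has the same invariant along the whole $t$-axis, yet its transversal singularity degenerates at $t=0$.

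Our approach uses no new invariant. It rests on three observations.
\begin{enumerate}
\item Along a stratum of weighted cones, the normal cone is described by a torsor. If its group is reductive, the torsor extends to the closure of the stratum after blow-ups and extraction of roots.
\item The grading lets us make all terms of higher order as divisible by the exceptional divisor as we wish. The extended torsor then describes the normal cone of a new model, and equisingularity passes automatically from the stratum to its closure.
\item Conversely, a functorial resolution of one suitable degeneration of a singularity produces a grading on it, and forces the group to be reductive.
\end{enumerate}

The classical resolution theorems are used as input. Torsors are extended by Kirwan's partial desingularization \cite{Ki}, in the form due to Edidin-Rydh \cite{ER}; for a related statement over discrete valuation rings see \cite{BIS}. Combining blow-ups with roots goes back to Rydh and Bergh (see \cite{Be}), the affine modifications in (2) are dilatations in the sense of N\'eron, and extending a sequence of blow-ups from an open set by closing up its centers is a device of Temkin \cite{Te12}.

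\section{Formulation of the main theorems}
The ground field $K$ is algebraically closed of characteristic zero; for other fields see Section \ref{se: fields}. A {\it variety} (resp. {\it orbivariety}) is a reduced separated scheme (resp. Deligne-Mumford stack) of finite type over $K$. Points are closed, and ``locally'' refers to the \'etale topology. A {\it pair} $(Y,\cI)$ is an orbivariety with a coherent sheaf of ideals. We identify $Y$ with the pair $(Y,0)$. A {\it derivation of a pair} is a $K$-derivation which preserves the ideal.

\begin{definition}
A {\it cone} $(A,I)$ is a finitely generated graded algebra $A=\bigoplus_{k\geq0}A_k$, with $A_0=K$, and a homogeneous ideal $I$. Let $\fg=\bigoplus\fg_k$ be the graded Lie algebra of its derivations and $H$ the group of its graded automorphisms. The cone is {\it reductive} if $\fg_k=0$ for $k<0$ and the identity component $H^\circ$ is reductive.

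A point $y$ of a pair $(Y,\cI)$ is {\it reductive} if for some reductive cone $(A,I)$
$$(\widehat\cO_{Y,y},\widehat\cI_y)\simeq(\widehat A[[s_1,\ldots,s_r]],\,I\widehat A[[s_1,\ldots,s_r]]).$$
\end{definition}

\begin{definition}
A {\it boundary} $E$ is a finite ordered family of effective Cartier divisors, its {\it members}; empty members are ignored. It is {\it transversal} to $(Y,\cI)$ if locally at every point the pair is a product $(Y_0,\cI_0)\times\bA^m$ in which the members through the point are the $m$ coordinate hyperplanes.
\end{definition}

If $E$ is transversal, then every point of $(Y,\cI)$ is a limit of points off $E$ having the same singularity. If $Y$ is smooth and $\cI=0$, transversal means simple normal crossing.

A {\it root blow-up of order $n\geq1$} is a blow-up followed by the $n$-th root construction along the exceptional divisor. The root is called its exceptional divisor. Order one gives ordinary blow-ups. In the next two theorems, commuting with smooth morphisms is understood up to blow-ups with empty centers, and the morphisms may induce automorphisms of $K$.

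\begin{enumerate}
\item {\bf Embedded Desingularization Except for Reductive Points}
\begin{theorem}\label{th: 1}
Let $\cI$ be a sheaf of ideals on a smooth variety $X$, and let $U\subset X$ be any dense open set consisting of reductive points of $(X,\cI)$. There is a sequence
$$X=X_0\longleftarrow X_1\longleftarrow\ldots\longleftarrow X_r=\widetilde X$$
of root blow-ups of smooth centers $C_i\subset X_i$ with the following properties.
\begin{enumerate}
\item The exceptional divisors on $X_i$ form a simple normal crossing boundary $E_i$, and $C_i$ has simple normal crossings with it.
\item All centers are disjoint from $U$, and $\widetilde X\setminus U$ is the support of $E_r$.
\item $E_r$ is transversal to $(\widetilde X,\widetilde\cI)$, where $\widetilde\cI$ is the ideal of the schematic closure of $V(\cI)\cap U$. In particular every singularity of $(\widetilde X,\widetilde\cI)$ already occurs on $U$.
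\item The sequence attached to $(X,\cI,U)$ commutes with smooth morphisms.
\item If the structure groups (Definition \ref{de: type}) of all points of $U$ are products of general linear groups, then all the blow-ups are ordinary.
\end{enumerate}
\end{theorem}

\item {\bf Resolution of Singularities Except for Reductive Points}
\begin{theorem}\label{th: 2}
Let $\cI$ be a sheaf of ideals on a variety $Y$, and let $U\subset Y$ be any dense open set consisting of reductive points of $(Y,\cI)$. There is a sequence of root blow-ups $\widetilde Y\to Y$, with centers disjoint from $U$, such that $\widetilde Y\setminus U$ is the support of a boundary transversal to $(\widetilde Y,\widetilde\cI)$. It has properties {\rm (d)} and {\rm (e)} above.
\end{theorem}

\item {\bf No Other Singularities Can Be Preserved}

A class $\cC$ of germs of pairs is {\it open} if it is preserved and reflected by smooth morphisms, and the points of any pair which belong to $\cC$ form an open set.
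\begin{theorem}\label{th: 3}
For an open class $\cC$ the following are equivalent.
\begin{enumerate}
\item All members of $\cC$ are reductive.
\item To every variety $Y$ with an ideal $\cI$ and a dense open set $U$ of points in $\cC$ one can assign, compatibly with smooth $K$-morphisms, a proper morphism of orbivarieties $\widetilde Y\to Y$ which is an isomorphism over $U$, such that $\widetilde Y\setminus U$ is the support of a boundary transversal to $(\widetilde Y,\widetilde\cI)$.
\end{enumerate}
\end{theorem}
\end{enumerate}

The hypothesis is easy to check in practice.

\begin{proposition}\label{pr: ex}
All points of the following pairs are reductive.
\begin{enumerate}
\item $(\bA^n,I)$, for any monomial ideal $I$.
\item $(\bA^n,(f))$, for any product $f$ of linear forms.
\item $(\bA^n,(f))$, for any weighted homogeneous $f$ with an isolated singularity.
\item Normal toric varieties.
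\item Quotients of smooth varieties by finite groups.
\item Reduced subschemes $V(\cI)$ of a smooth $X$ such that all points of $(X,\cI)$ are reductive.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{co: 1}
\begin{enumerate}
\item A variety with only reductive points, for instance a locally toric one, is the complement of a transversal boundary in a proper orbivariety.
\item The open class generated by an isolated hypersurface singularity satisfies Theorem \ref{th: 3}{\rm (b)} if and only if the singularity is weighted homogeneous.
\end{enumerate}
\end{corollary}

\begin{remarks}
\begin{enumerate}
\item A smooth point has trivial structure group, and a smooth subvariety of codimension $c$ has group $GL_c$. So when $U$ is the complement of the singular locus no roots occur, and we get back functorial embedded and nonembedded desingularization as in \cite{Wl05}.
\item The Whitney umbrella shows that roots cannot be avoided in general \cite{Ko}.
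\item If $\cI$ is invertible in Theorem \ref{th: 1}, its total transform is $\widetilde\cI$ times a monomial in $E_r$. For other ideals we make no assertion about the total transform. Nor do we assert compatibility with embeddings of ambient varieties.
\end{enumerate}
\end{remarks}

\section{Preliminaries}
We call a construction {\it canonical} if it commutes with smooth surjective morphisms, and {\it functorial} if it commutes with all smooth morphisms. Several constructions below depend on integers which must be large or divisible enough. We always take the lexicographically least values for which the construction is defined and gives the stated conclusion. This condition is local in the smooth topology, so the result is canonical.

\subsection{Results used}\label{se: used}
Let $X$ be smooth with a simple normal crossing boundary $D$. A root blow-up is {\it admissible} if its center is smooth and has simple normal crossings with $D$. The new boundary consists of the strict transforms of the members of $D$, followed by the exceptional divisor. The following sequences of ordinary blow-ups exist and are functorial. Hence they exist for orbivarieties as well.

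\begin{itemize}
\item[(R1)] Any variety is resolved by blow-ups with centers over its singular locus \cite{BM08}, \cite{Te12}.
\item[(R2)] Any generically nonzero ideal on $(X,D)$ becomes a monomial in the new exceptional divisors after admissible blow-ups with centers over its zero set \cite{Wl05}, \cite{Te18}.
\item[(R3)] For any reduced $C\subset X$ there are admissible blow-ups after which the strict transform of $C$ is smooth and has simple normal crossings with the boundary. Their centers lie over the points of $C$ where these properties fail \cite{Te18}.
\end{itemize}

We also use the following three results.

{\it Artin approximation} \cite{Ar}. A system of polynomial equations over the henselization of a local ring of a variety has a solution if it has one in the completion. In particular two germs with finite lists of ideals which are formally isomorphic have a common \'etale neighborhood.

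{\it Zariski's lemma.} If $\xi$ is a derivation of a complete local $K$-algebra $R$, and $\xi s$ is a unit for some nonunit $s$, then $R\simeq(R/s)[[s]]$ in such a way that all $\xi$-stable ideals are extended from $R/s$. In $R_0[[s]]$, the $\partial_s$-stable ideals are those extended from $R_0$.

{\it Reduction of stabilizers} \cite{ER}. Let $\pi:\cX\to M$ be the good moduli space of a GIT quotient stack. Suppose that $\pi$ is an isomorphism over an open set $S$ with dense preimage. Then a canonical sequence of saturated blow-ups, trivial over $S$, turns $\cX$ into a Deligne-Mumford stack with finite inertia. The saturated blow-up of an ideal $\cJ$ replaces $M$ with the blow-up of $\pi_*(\cJ^k)$, for $k$ divisible enough.

\begin{lemma}\label{le: ext}
A sequence of root blow-ups of an open subset of $Y$ extends functorially to $Y$, with centers over the closure of the images of the given centers. An admissible sequence has an admissible extension of this kind.
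\end{lemma}
\noindent{\bf Proof.} Replace the centers successively with their schematic closures. In the admissible case apply (R3) to each closure before blowing it up. \qed

\subsection{Reductive points and their strata}
Let $(A,I)$ be a reductive cone. Put $R=\widehat A[[s_1,\ldots,s_r]]$ and $F^k=A_{\geq k}R$. We call $V(F^1)=\Spec K[[s]]$ the {\it stratum}. The {\it rank} of any pair at a point is the dimension of the space of tangent vectors spanned by its derivations. It is lower semicontinuous.

\begin{lemma}\label{le: slice}
All derivations of $(R,IR)$ preserve the ideals $F^k$. For nonunits $f_1,\ldots,f_q\in R$ the following are equivalent.
\begin{enumerate}
\item There are derivations $\xi_i$ of $(R,IR)$ with $\det(\xi_if_j)$ invertible.
\item The $f_j$ restrict to part of a coordinate system on the stratum.
\item There is an $\widehat A$-linear automorphism of $R$ with $s_j\mapsto f_j$ for $j\leq q$.
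\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} The derivations are generated by $\fg$ and the $\partial/\partial s_i$. Since $\fg$ has no part of negative degree, they preserve $F^k$. They induce all derivations of $R/F^1$, so (1) and (2) are equivalent. Under (2), complete the $f_j$ to $r$ such functions. The substitution $s_j\mapsto f_j$ is a surjective endomorphism of $R$, hence an automorphism. Clearly (3) implies (2). \qed

\medskip
Thus $r$ is the rank, and $(\widehat A,\widehat I)$ is determined by the point: it is the quotient by any $r$ functions satisfying (1). Likewise reductivity is preserved and reflected by smooth morphisms. By Artin approximation, {\it a boundary is transversal near a reductive point if and only if its equations restrict to part of a coordinate system on the stratum.}

\begin{lemma}\label{le: grading}
The grading of a reductive cone can be chosen so that the cone remains reductive and, for every $r$, all $K$-semilinear automorphisms of $(R,IR)$ preserve the ideals $F^k$.
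\end{lemma}
\noindent{\bf Proof.} First let $r=0$. Let $\fm$ be the maximal ideal and $G$ the group of semilinear automorphisms. The kernel of the action of $H^\circ$ on $\fm/\fm^2$ is unipotent, hence trivial. So $\fm/\fm^2$ is a faithful and completely reducible module over $\fg_0=\operatorname{Lie}H$. An element of $\widehat\fg=\prod\fg_k$ has the same eigenvalues on $\fm/\fm^2$ as its part of degree zero. By Engel's theorem, $\fn=\prod_{k>0}\fg_k$ is therefore the largest ideal of $\widehat\fg$ acting nilpotently on $\fm/\fm^2$. Consequently $G$ preserves $\fn$ and acts on $\fg_0=\widehat\fg/\fn$ and on its center, which is the Lie algebra of a torus.

Let $\epsilon$ be the Euler derivation. All elements of its $G$-orbit in $\fg_0$ are central and have the same eigenvalues on $\fm/\fm^2$. So the orbit is a finite set $\{\epsilon_i\}$, and each $\epsilon_i$ has positive integral eigenvalues on $A_{>0}$. Write $\phi\epsilon\phi^{-1}=\epsilon_i+\nu$ with $\phi\in G$ and $\nu\in\fn$. For all $c\in K\setminus{\bf Z}_{>0}$ the map $\ad\epsilon-c$ is bijective on $\fn$, and hence so is $\ad(\epsilon_i+\nu)-c$. Passing to the finite dimensional quotients $\fn/\prod_{l>k}\fg_l$, we see that $\ad\epsilon_i$ has positive integral eigenvalues on $\fg_k$ for $k>0$.

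Regrade $A$ by $\epsilon'=\sum\epsilon_i$. This changes neither $\fg_0$ nor $\fn$, so the cone is still reductive. For $\phi\in G$ we now have $\phi\epsilon'\phi^{-1}=\epsilon'+\nu$ with $\nu\in\fn$. If $f$ has new degree $k$, then $\phi(f)$ is an eigenvector of $\epsilon'+\nu$ with eigenvalue $k$. Its lowest term thus has degree $k$, as required.

For arbitrary $r$, Lemma \ref{le: slice} allows us to assume that $\phi(s_i)=s_i$. The ideal $\phi(F^k)$ is stable under all derivations of the pair, so it is extended from $\widehat A$. By the case $r=0$ it equals $F^k$ modulo $(s)$. Hence it equals $F^k$. \qed

\begin{definition}\label{de: type}
The {\it type} of a reductive point is the class of $(\widehat A,\widehat I)$ up to semilinear isomorphism. For each type we fix a cone graded as in Lemma \ref{le: grading}, and we use only this cone and its conjugates under automorphisms of $K$. Its group $H$ is the {\it structure group}. We also fix a total order on types in which a larger $\dim A$ gives a larger type.
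\end{definition}

\begin{lemma}\label{le: strata}
Let all points of $(V,\cI)$ be reductive. Write $V_\tau$, $V_{\geq\tau}$, $V_{>\tau}$ for the sets of points of type $\tau$, $\geq\tau$, $>\tau$.
\begin{enumerate}
\item Finitely many types occur, $V_{\geq\tau}$ is closed, and $V_\tau$ is smooth.
\item If $S=V_\tau$ is closed, the ideals $F^k$ come from coherent ideals $F^k\subset\cO_V$, trivial off $S$. Over each component of $S$, the graded isomorphisms
$$(A,I)\otimes\cO_S\longrightarrow(\gr_F\cO_V,\gr_F\cI)$$
form an $H$-torsor $P$. Both $F^k$ and $P$ are functorial.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} Locally the pair is $(\Spec A,I)\times\bA^r$. The type is constant on $0\times\bA^r$. Elsewhere the Euler field does not vanish, so the rank exceeds $r$ and the cone has smaller dimension. This gives (1). By Lemma \ref{le: grading} the ideals $A_{\geq k}\cO$ on different charts agree in all completions, so they glue. The charts provide local sections of $P$. \qed

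\subsection{A criterion for equisingularity}
Fix minimal homogeneous generators of $A$, of degrees $w_1,\ldots,w_n$. Let $J_1\subset J_2\subset K[X_1,\ldots,X_n]$ be the preimages of $0$ and of $I$, and fix homogeneous generators of these ideals. For functions $x=(x_1,\ldots,x_n)$, denote by $\langle x\rangle_k$ the ideal generated by the monomials in $x$ of weight at least $k$.

\begin{lemma}\label{le: crit}
Let $(W,\cI)$ be an affine pair and $T\subset W$ a smooth connected subvariety with ideal $(x_1,\ldots,x_n)$. Assume the following.
\begin{enumerate}
\item $f(x)\in\langle x\rangle_{\deg f+1}$ for the generators $f$ of $J_1$, and $f(x)\in\cI+\langle x\rangle_{\deg f+1}$ for the generators $f$ of $J_2$.
\item Some point $y\in T$ is reductive with stratum $T$. Moreover $x_i\in F^{w_i}$ at $y$, and the initial forms of the $x_i$ define an isomorphism
$$(A,I)\otimes\widehat\cO_{T,y}\simeq(\gr_F\widehat\cO_{W,y},\gr_F\widehat\cI_y).$$
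\end{enumerate}
Then every point of $T$ is reductive, with cone $(A,I)$ and stratum $T$.
\end{lemma}
\noindent{\bf Proof.} Put $B=K[T]\subset\widehat B=\widehat\cO_{T,y}$. Since $B$ is smooth, the completion of $W$ along $T$ is $B[[X]]/\cJ_1$, with $X_i\mapsto x_i$. Let $\cJ_2$ be the preimage of $\cI$. Orders and initial forms refer to the weights of the $X_i$. By (2) the ideal $\cJ_a\widehat B[[X]]$ has initial ideal $J_a\widehat B[X]$, for $a=1,2$. Together with (1) this shows that $\cJ_a$ has initial ideal $J_aB[X]$.

The Euler derivation at $y$ acts on $\gr^k_F$ as multiplication by $k$. It therefore lifts to a derivation of $\widehat B[[X]]$ which preserves both ideals and has the form
$$\eta=\sum w_iX_i\frac{\partial}{\partial X_i}+\nu_1+\nu_2+\ldots,\qquad \deg\nu_i=i.$$

Say that the ideals are {\it $j$-standard} if each generator $f$ of $J_a$ has a lift $f+f'\in\cJ_a$ with $f'$ of order at least $\deg f+j$. Then all homogeneous elements of $J_a\widehat B[X]$ have such lifts in $\cJ_a\widehat B[[X]]$. The ideals are $1$-standard. Suppose they are $j$-standard. Let $f$ be a generator of degree $k$ and let $\theta_f$ be the part of $f'$ of degree $k+j$. Modulo terms of order greater than $k+j$,
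$$(\eta-k)(f+f')\equiv\nu_1f+\ldots+\nu_{j-1}f+(\nu_jf+j\theta_f).$$
The left side lies in $\cJ_a\widehat B[[X]]$, so the lowest term on the right lies in $J_a\widehat B[X]$. Subtracting its lift does not affect the other displayed terms. Repeating this we get $\nu_jf+j\theta_f\in J_a\widehat B[X]$.

Consider the conditions
$$\xi f+\theta_f\in J_aB[X]\qquad\text{for all generators $f$ of $J_a$, $a=1,2$,}$$
on a $B$-linear derivation $\xi$ of $B[X]$ of degree $j$. They form a linear system with coefficients in $K$ and right side in $B$. Since the $f$ have constant coefficients, we have just solved it over $\widehat B$. So it has a solution over $B$. After the substitution $X_i\mapsto X_i+\xi X_i$ the ideals become $(j+1)$-standard, and $\eta$ keeps its form. These substitutions converge. In the limit $\cJ_a$ contains $J_a$, and comparing initial ideals gives $\cJ_a=J_aB[[X]]$. \qed

\subsection{Extending torsors}

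\begin{lemma}\label{le: torsor}
Let $T$ be a smooth orbivariety with a simple normal crossing boundary, and $S$ the complement of some of its members. Let $H$ be a linear algebraic group with $H^\circ$ reductive, $\Lambda$ a faithful representation, and $P$ an $H$-torsor on $S$. Let $\cG$ be a coherent extension of $P\times^H\Lambda$ to $T$. Then there are a canonical sequence of admissible root blow-ups $T'\to T$, with centers off $S$, and a canonical extension of $P$ to $T'$. If $H$ is a product of general linear groups, the blow-ups are ordinary.
\end{lemma}
\noindent{\bf Proof.} Apply (R2) to the first nonzero Fitting ideal of $\cG$ and divide the pullback of $\cG$ by its torsion. We may thus assume that $\cG$ is locally free. Adding the inverse determinant to $\Lambda$ and to $\cG$, we may assume that $H\subset SL(\Lambda)$. Then $P$ is closed in the vector bundle $\Hom(\Lambda,\cG)_{|S}$. Let $\overline P$ be its closure in the projective completion of $\Hom(\Lambda,\cG)$, with hyperplane at infinity $z=0$. Let $\bigoplus\cB_k$ be the homogeneous coordinate algebra of $\overline P$ over $T$. Over $S$, the sheaves $z^{-k}\cB_k$ exhaust the functions on $P$.

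If $H=\prod GL(\Lambda_i)$, then $(\Lambda_i\otimes\cB_k)^H$ is a coherent extension of $P\times^H\Lambda_i$ for large $k$. We make these sheaves locally free as above and take the product of their frame bundles.

In general, the algebra of invariants over $S$ is $\cO_S[z]$. So the semistable locus $\overline P^{ss}$ restricts to $P$ over $S$, and the GIT quotient is the blow-up of the fractional ideal $z^{-k}\cB_k^H$, for $k$ divisible enough. After multiplication by a power of the ideal of $T\setminus S$, this is an ideal trivial on $S$. Apply reduction of stabilizers to $[\overline P^{ss}/H]$, locally on $T$, and glue. We obtain a sequence of blow-ups $T_0\to T$ with centers off $S$, and a stack $\cT\to T_0$, isomorphic to $S$ over $S$, to which $P$ extends. Locally on $T_0$ we have $\cT=[Q/\Gamma]$, where $\Gamma$ is a finite group and $Q$ is finite over $T_0$ (see \cite[Lemma 2.2.3]{AV}).

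By (R2), an admissible sequence $T_1\to T$ with centers off $S$ dominates $T_0$. Let $T'\to T_1$ be the sequence of root blow-ups of order $n$ whose centers are the members disjoint from $S$. If $n$ is divisible by the orders of the groups $\Gamma$, Abhyankar's lemma extends the $\Gamma$-torsor $Q_{|S}$ to a $\Gamma$-torsor $Q'$ over $T'$. Since $Q'$ is normal and $Q$ is finite over $T_0$, the identity over $S$ extends to $Q'\to Q$. This gives local morphisms $T'\to\cT$. They glue, because $T'$ is normal and $\cT$ has finite diagonal. We pull the torsor back to $T'$. \qed

\subsection{Diagonal dilatations}
Let $X$ be smooth with a simple normal crossing boundary $D$. Let $T\subset X$ be smooth, closed and transversal to $D$. Let $b=0$ be a Cartier divisor whose support is a union of members of $D$. By a {\it monomial} we mean here a monomial in the equations of these members. A subalgebra $\cB\subset\cO_X[1/b]$ of finite type is {\it diagonal} if, locally at each point of $T$,
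$$\cB=\cO_X[z_1/m_1,\ldots,z_n/m_n],$$
where the $z_l$ are minimal generators of the ideal of $T$ and the $m_l$ are monomials.

\begin{lemma}\label{le: diag}
For a diagonal $\cB$ there is a canonical sequence of ordinary admissible blow-ups, with centers over $V(b)$, whose result coincides with $\Spec\cB$ near the strict transform of $T$. This strict transform is isomorphic to $T$ and transversal to the new boundary.
\end{lemma}
\noindent{\bf Proof.} Let $\beta=0$ be a member contained in $V(b)$. Near $T$ the coherent ideal $\cO_X\cap\beta\cB$ is generated by $\beta$ and those $z_l$ for which $\beta$ divides $m_l$. Indeed this holds in a polynomial ring, and it is preserved by flat base change. Apply (R3) to the zero set of this ideal, which changes nothing near $T$, and blow up its strict transform. Near the strict transform of $T$ we have adjoined these $z_l/\beta$, and $\beta=0$ is now the exceptional divisor. The algebra generated by $\cB$ is again diagonal, and every positive exponent of $\beta$ in the $m_l$ has dropped by one. Treat the members in their order, and repeat until $\cB=\cO$ near $T$. \qed

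\section{Resolution algorithm}
We treat Theorem \ref{th: 1} (the {\it embedded case}) and Theorem \ref{th: 2} (the {\it general case}) together.

\begin{definition}
A {\it model} $(Y,V,\cI,E)$ consists of an orbivariety $Y$, a dense open set $V\subset Y$, an ideal $\cI$ on $V$ such that all points of $(V,\cI)$ are reductive, and a boundary $E$ on $V$ transversal to $(V,\cI)$. In the embedded case $Y$ is smooth and carries a simple normal crossing boundary $D$ with $D_{|V}=E$.

An {\it improvement} is a model $(Y',V',\cI',E')$ such that
\begin{enumerate}
\item $Y'\to Y$ is a sequence of root blow-ups with centers off $V$, admissible in the embedded case;
\item $V\subset V'$, and $\cI',E'$ restrict to $\cI,E$ on $V$;
\item $V'\setminus V$ is contained in the support of $E'$.
\end{enumerate}
\end{definition}

By transversality $V_\tau$ is dense in $V'_\tau$. In particular an improvement creates no new types.

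\begin{proposition}\label{pr: alg}
Every model has a canonical improvement with $V'=Y'$.
\end{proposition}

\noindent{\bf Proof.} We go through the types which occur, in decreasing order. Assume that $V_{>\tau}$ is closed in $Y$. We shall construct an improvement for which $V'_{\geq\tau}$ is closed in $Y'$. After the last type, $V'$ is closed and dense, so $V'=Y'$.

All centers will lie over $Y\setminus V$, so we can remove $V_{>\tau}$ from $Y$. Then $S=V_\tau$ is closed in $V$. We must bring its closure $T$ into the open set of the model. We keep the letters $Y$ and $T$ after each blow-up. A root blow-up of $T$ is always performed on $Y$, with the same center and order; the closure of $S$ in the result is the given root blow-up of $T$.

\medskip
{\bf Step 1. Resolving the closure of the stratum.}

In the general case blow up the reduced complement of $V$. Apply (R1) to $T$, then (R2) to the ideal of $T\setminus S$. Then apply (R3) to the closures of the members of $E_{|S}$, adding them to the boundary of $T$ one at a time. By Lemma \ref{le: slice}, $E_{|S}$ has simple normal crossings, so no center meets $S$.

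In the embedded case apply (R2) to the ideal of $Y\setminus V$ and (R3) to $T$. No component of $T$ lies in $D$, so $T$ becomes transversal to $D$. We give it the boundary $D_{|T}$. Admissible root blow-ups of $T$ with centers off $S$ are then admissible on $Y$ and preserve this transversality.

In both cases $Y\setminus V$ is now the support of a Cartier divisor, with local equation $b$. Moreover $T$ is smooth and has a simple normal crossing boundary extending $E_{|S}$, and $T\setminus S$ is a union of members $B_j$. On each component of $T$ we use the corresponding cone $(A,I)$.

\medskip
{\bf Step 2. Extending the normal cone.}

Regard $F^k$ and $\cI$ as ideals of $\cO_Y[1/b]$. Let $d\geq1$ be the least integer such that $A$ is generated in degrees at most $d$. Apply Lemma \ref{le: torsor} to the torsor $P$ of Lemma \ref{le: strata}, with
$$\Lambda=\bigoplus_{k=1}^dA_k,\qquad \cG=\bigoplus_{k=1}^d(F^k\cap\cO_Y)/(F^{k+1}\cap\cO_Y).$$
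Now $P$ is defined on $T$. Put $\cA_k=P\times^HA_k$. We have surjections $\ini_k:F^k\to\cA_k[1/b]$ with kernels $F^{k+1}$. This is the only step in which roots are taken.

\medskip
{\bf Step 3. The dilatation.}

\quad{\bf Step 3a. Construction.} For $1\leq k\leq d$ put
$$M_k=\{f\in F^k\cap b^{-c}\cO_Y\mid \ini_kf\in\cA_k\}.$$
These sheaves are coherent, and $M_k[1/b]=F^k$. Choose $c$ so large that $M_k\to\cA_k$ is onto. Let $Q_0=\cO_Y$, and let $Q_k$ be the sum of the products $M_{k_1}\cdots M_{k_m}$ with $\sum k_i=k$. Since $A$ is generated in degrees at most $d$, we have $Q_k[1/b]=F^k$ for all $k$. For an integer $N$ define
$$L_k=b^{-Nk}M_k,\qquad \cR=\cO_Y[L_1,\ldots,L_d],\qquad \Phi^k=\sum_{l\geq k}b^{-Nl}Q_l\subset\cR.$$
Then $\Spec\cR$ is open in the blow-up of the ideal $\prod_k\big(b^cM_k+(b^{c+Nk})\big)$, which is trivial on $V$. Put $\cI'=\cI\cap\cR$.

\quad{\bf Step 3b. Equisingularity along $T$.} Any section $g$ of $F^{k+1}$ on an affine chart lies in $b^{-a}Q_{k+1}$ for some $a$ independent of $N$. Hence
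\begin{equation}\label{eq: small}
b^{-Nk}g\in b\,\Phi^{k+1}\qquad\text{for } N\gg0.
\end{equation}
Cover $Y$ by finitely many affine charts on which $P$ is trivial. We shall apply (\ref{eq: small}) to finitely many sections on each. Lift the generators of $A$ to $u_i\in M_{w_i}$, and put $x_i=b^{-Nw_i}u_i\in L_{w_i}$.

Let $\fp\subset\cO_Y$ be the ideal of $T$. Applying (\ref{eq: small}) to its generators gives $\fp\subset b\,\Phi^1$. As $\Phi^1\subset F^1$, we get $\cR/\Phi^1=\cO_T$. Thus $V(\Phi^1)$ is proper over $Y$ and is the closure of $S$ in the blow-up. We identify it with $T$.

A generator of $M_k$ differs by a section of $F^{k+1}$ from a polynomial of weight $k$ in the $u_i$, with coefficients in $\cO_Y$. So (\ref{eq: small}) gives $L_k\subset\langle x\rangle_k+\Phi^{k+1}$. Taking products, $\Phi^k=\langle x\rangle_k+\Phi^{k+1}$ for all $k$. Since $\Phi^{kd}\subset(\Phi^1)^k$, Krull's intersection theorem shows that
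\begin{equation}\label{eq: Phi}
\Phi^k=\langle x\rangle_k\qquad\text{at all points of } T.
\end{equation}

If $f$ is a generator of $J_1$ of degree $k$, then $f(u)\in F^{k+1}$. If it is a generator of $J_2$, then $f(u)+g\in\cI$ for some $g\in F^{k+1}$. Divide by $b^{Nk}$. By (\ref{eq: small}) and (\ref{eq: Phi}), condition (1) of Lemma \ref{le: crit} holds for $(\Spec\cR,\cI')$ near $T$. Condition (2) holds at the points of $S$, because the $u_i$ define a section of $P$ and the rescaling by $b^{-Nw_i}$ belongs to $H$. Therefore all points of $T$ are reductive of type $\tau$, with stratum $T$.

\medskip
{\bf Step 4. Passing to the new model.}

\quad{\bf Step 4a. The general case.} Let $Y'$ be the blow-up of Step 3a. Let $E'$ consist of the schematic closures of the members of $E$ and the preimages of the $B_j\subset Y$. We check that near $T$ these are Cartier divisors restricting to the boundary of $T$.

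At a point of $T$, lift the equations of the $B_j$ through it to $\beta_j\in\cO_Y$. Modulo $\fp\subset b\,\Phi^1$, the function $b$ is a unit times $\prod\beta_j^{m_j}$, with all $m_j>0$. So in the local ring of $\cR$ it is exactly a unit times this product. Hence the preimage of $B_j$ is $V(\beta_j)$, and these divisors cover $Y'\setminus V$ near the point.

Let $Z$ be a member of $E$. Lift a local equation of $Z_T=\overline{Z\cap S}$ to $\cO_Y$. Adding a section of $F^1$ we get a section $h$ of the ideal of $Z$. For large $N$, (\ref{eq: small}) shows that $h\in\cR$ and that $h_{|T}$ is the given equation. Near $Z\cap S$ the function $h$ generates the ideal of $Z$. Also $\gr_\Phi(\cR/h)=A\otimes\cO_{Z_T}$, and a section of this sheaf which vanishes on $Z\cap S$ is zero. By Krull's theorem, $h$ generates the ideal of the closure of $Z$ at all points of $T$.

By Lemma \ref{le: slice}, $E'$ is transversal near $T$.

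\quad{\bf Step 4b. The embedded case.} Here $A$ is a polynomial ring and $\Spec\cR$ is smooth along $T$. We do not perform the blow-up of Step 3a. Instead we reach a rescaling of the $x_i$ by four admissible sequences. We keep writing $\fp$ for the current ideal of $T$.

(i) The map $\fp/\fp^2\to\Phi^1/(\Phi^1)^2$ of vector bundles on $T$ is an isomorphism over $S$. Apply (R2) on $T$ to the product of its ideals of minors. A matrix over a local domain whose ideals of minors are all principal is equivalent to a diagonal one. These blow-ups multiply the ideal of $T$ by a monomial. So at each point of the new $T$ there are generators $z_l$ of $\fp$, and functions $\widetilde x_l$ obtained from the $x_i$ by an invertible matrix over $\cO_Y$, such that
$$\widetilde x_l=m_lz_l+q_l,\qquad q_l\in\fp^2[1/b],$$
where the $m_l$ are Laurent monomials.

(ii) Apply Lemma \ref{le: diag} to $\cO[\fp/b^a]$ for large $a$. With $z_l=b^az'_l$, the term $q_l$ acquires the factor $b^{2a}$. So $\widetilde x_l=m'_lz''_l$, where $m'_l=b^am_l$ is now regular and the $z''_l\equiv z'_l \pmod{\fp^2}$ generate the new $\fp$. For large $a$ also $L_k\subset\fp$ near $T$. Hence the local rings at the points of $T$ dominate those of $\cR$ at the corresponding points. By (\ref{eq: Phi}), near $T$ we have
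$$x_i\in L_{w_i}\cO,\qquad L_k\cO\subset\langle x\rangle_k,\qquad \sum_k L_k\cO=(x_1,\ldots,x_n)=(m'_1z''_1,\ldots,m'_nz''_n).$$

(iii) Choose $e$ so that all $m'_l$ divide $b^e$. Then $\cO[L_1/b^e,\ldots,L_d/b^e]$ is diagonal. After Lemma \ref{le: diag} is applied to it, $\fp$ is generated by the $x_i/b^e$.

(iv) Now $\cO[L_1/b^e,\ldots,L_d/b^{de}]$ equals $\cO[x_i/b^{ew_i}]$ near $T$, so it is diagonal. After Lemma \ref{le: diag} is applied to it, $\fp$ is generated by the $x'_i=x_i/b^{ew_i}$.

Let $Y'$ be the result, $E'$ its boundary and $\cI'=\cI\cap\cO_{Y'}$. Dividing the relations $f(x)\in\cI'+\langle x\rangle_{k+1}$ of Step 3b by $b^{ek}$, we see that the $x'_i$ satisfy the assumptions of Lemma \ref{le: crit}. So all points of $T$ are reductive with stratum $T$. Since $T$ meets $E'$ transversally, $E'$ is transversal to $(Y',\cI')$ near $T$.

\quad{\bf Conclusion of Step 4.} In both cases let $\cI'=\cI\cap\cO_{Y'}$. Let $V'$ be the largest open set on which $E'$ is a boundary transversal to $(Y',\cI')$ with support containing the complement of $V$. It contains $V$ and $T$. Each point of $V'$ is a limit of points of $V$ with the same singularity. So all points of $V'$ are reductive, no point of type greater than $\tau$ has been added, and $V'_\tau=T$. This is the required improvement. \qed

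\subsection{Two examples}
In both examples $U$ is the complement of the origin and $T$ is the $t$-axis. We indicate only the substitutions which matter.

For $xy(x+ty)$ the torsor is trivial. Its extension is given by the lattice spanned by $x$ and $ty$. The dilatation $x=t^Nx'$, $ty=t^Ny'$ gives the strict transform $x'y'(x'+y')$, which does not depend on $t$.

For the Whitney umbrella $x^2-ty^2$ the monodromy exchanges the two branches, so the torsor does not extend. The root blow-up of order two of the origin gives $t=s^2$ and $x_1^2-s^2y_1^2$. Now $x_1=s^Nx'$, $sy_1=s^Ny'$ gives $x'^2-y'^2$.

\section{Conclusion of the resolution algorithm}

\subsection{Commutativity with smooth morphisms}
Proposition \ref{pr: alg}, applied to the model $(Y,U,\cI_{|U},\emptyset)$, gives a canonical sequence as in Theorems \ref{th: 1} and \ref{th: 2}. It need not commute with open embeddings, since the integers in it are chosen globally. We now correct this. The correction uses a well-ordering, so it is a proof of existence.

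We write $Y$ for a triple $(Y,U,\cI_{|U})$ as in the theorem being proved. Smooth morphisms of triples are required to pull back $U$ and $\cI_{|U}$. Well-order a set of representatives $Y_\alpha$ of the isomorphism classes of affine triples. Let $Y^\alpha\subset Y$ be the union of the images of those smooth $W\to Y$ for which $W$ admits a smooth morphism to $Y_\alpha$. These open sets cover $Y$ and commute with smooth morphisms.

By transfinite recursion we construct functorial improvements $\Psi_{<\alpha}(Y)$ whose open set $V$ is the preimage of $U\cup\bigcup_{\beta<\alpha}Y^\beta$. Step $\alpha$ is as follows. Apply Proposition \ref{pr: alg} to $\Psi_{<\alpha}(Y^\alpha\sqcup Y_\alpha)$ and keep the part lying over $Y^\alpha$. Extend it to $\Psi_{<\alpha}(Y)$ by Lemma \ref{le: ext}, and add the preimage of $Y^\alpha$ to $V$. The ideals and the boundaries agree on the overlap, so this is an improvement. The step is trivial if $Y^\alpha\subset\bigcup_{\beta<\alpha}Y^\beta$. As $Y$ is noetherian, only finitely many steps are nontrivial.

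It remains to see that step $\alpha$ is functorial. Choose a smooth surjection $W\to Y^\alpha$ with a smooth morphism $W\to Y_\alpha$. Then $W\sqcup Y_\alpha$ maps smoothly onto both $Y^\alpha\sqcup Y_\alpha$ and $Y_\alpha$. By canonicity, the pullback of our sequence to $W$ is the pullback of the one fixed sequence attached to $\Psi_{<\alpha}(Y_\alpha)$. If $Y'\to Y$ is smooth, the same description applies to the cover $W\times_YY'$ of $(Y')^\alpha$. Hence the sequence for $Y'$ and the pullback of the sequence for $Y$ agree over $(Y')^\alpha$, and by Lemma \ref{le: ext} they agree everywhere.

At the end $V$ is the whole orbivariety, and the support of the boundary is the complement of $U$. By transversality the ideal is that of the closure of $V(\cI)\cap U$. Roots are taken only in Step 2, along centers in the closure of a stratum whose structure group is not a product of general linear groups. Under the assumption of (e), these centers are empty over $Y$. Theorems \ref{th: 1} and \ref{th: 2} are proved. \qed

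\subsection{Ground fields which are not algebraically closed}\label{se: fields}
The construction commutes with semilinear isomorphisms. So if the data are defined over a field $k$ with algebraic closure $K$, all centers and boundaries are stable under $\operatorname{Gal}(K/k)$ and descend to $k$. Thus Theorems \ref{th: 1} and \ref{th: 2} hold over any field of characteristic zero, with reductivity tested over the algebraic closure.

\subsection{Necessity of the reductive condition}
We prove Theorem \ref{th: 3}. By Theorem \ref{th: 2}, (a) implies (b). Assume (b).

\begin{lemma}\label{le: lift}
A derivation $\xi$ of $(Y,\cI)$ which preserves an ideal $\cJ$ defining $Y\setminus U$ lifts to $\widetilde Y$.
\end{lemma}
\noindent{\bf Proof.} Let $y\in Y$, and let $u$ be the coordinate on $\bA^1$. The homomorphism $\exp(u\xi):\cO_{Y,y}\to\widehat\cO_{Y,y}[[u]]$ is congruent to $1+u\xi$ modulo $u^2$, and maps $\cI$ and $\cJ$ into their extensions. These are polynomial conditions. By Artin approximation they are satisfied by a morphism $q:W\to Y$ from an \'etale neighborhood $W$ of $(y,0)$ in $Y\times\bA^1$. The map $(q,u)$ induces an automorphism of $\widehat\cO_{Y,y}[[u]]$. So, after shrinking $W$, the morphism $q$ is smooth and by noetherianity it pulls back $\cI$ and $\cJ$ to the same ideals as the projection $p$ does. Hence $p^*\widetilde Y\simeq q^*\widetilde Y$. Modulo $u^2$ this is, near $y$, an automorphism of $\widetilde Y\times\Spec K[u]/(u^2)$ covering $1+u\xi$. Composing it with the inverse of its reduction modulo $u$ gives the lift. \qed

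\medskip
{\bf The test degeneration.} Represent a member of $\cC$ by a point $y$ of an affine pair $(\Spec O,I_0)$ all of whose points lie in $\cC$. By Zariski's lemma and Artin approximation we may assume that the rank at $y$ is zero. Then the Lie algebra $\fg$ of derivations of $(O,I_0)$ preserves the maximal ideal $\fm$ of $y$. We may assume $\fm\neq\fm^2$. Choose $\fg$-stable ideals
$$\fm=\fm_0\supset\fm_1\supset\ldots\supset\fm_e=\fm^2$$
whose successive quotients are simple $\fg$-modules. Let $\fn\subset\fg$ consist of the derivations acting trivially on all these quotients. Put
$$O'=O[t,\ t^{-e-i}\fm_i\ (0\leq i<e)],\qquad Y=\Spec O',\qquad \cI=I_0[t^{\pm1}]\cap O',$$
and let $U=\Spec O[t^{\pm1}]$. Since $t^{-2e}\fm^2\subset O'$, the derivations in $\fg$ and in $t^{-1}\fn$, as well as $t\partial_t$, preserve $O'$. They also preserve $\cI$ and $(t)$. By Lemma \ref{le: lift} they all lift to $\widetilde Y$.

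The closure in $\widetilde Y$ of the curve $y\times{\bf G}_m$ contains a point $\widetilde y$ over $t=0$. The rank is one along the curve, hence at most one at $\widetilde y$. By transversality exactly one member of the boundary passes through $\widetilde y$, and the complete local ring is $R=R'[[s]]$, with $\widetilde\cI R$ extended from an ideal $I'\subset R'$. Let $\fm'$ be the maximal ideal of $R'$. The ideal $\fp$ of the closure of the curve is stable under all derivations of the pair, in particular under $\partial_s$. So $\fp=\fm'R$.

The function $t$ divides a power of $s$. Modulo each minimal prime of $R'$ it is therefore a unit times $s^n$, where $n$ can be read off modulo $\fp$. As $R'$ is reduced, the same holds in $R$. Changing $s$, we may assume that $t=s^n$.

\medskip
{\bf The grading.} The derivation $\theta=nt\partial_t$ of $R$ kills $O$ and satisfies $\theta s=s$. Let $\epsilon$ be the derivation of $(R',I')$ induced by $-\theta$.

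We use the following remark twice. Let $N$ be a finite dimensional vector space and $M\subset N((s))$ a $K[[s]]$-lattice stable under $s\partial_s$. Then $M=\prod s^{-k}N_k$ for a decreasing filtration $N_k$ of $N$. So $-s\partial_s$ is diagonalizable on $M/sM$, with eigenspace $N_k/N_{k+1}$ for the eigenvalue $k$. The eigenvalues are nonnegative if $N\subset M$, and positive if $N\subset sM$.

First take $M=\fp/\fp^j$ and $N=\fm/\fm^j$. We have $M[1/s]=N((s))$ because $R[1/s]$ is flat over $O[t^{\pm1}]$, and $N\subset sM$ because $\fm\subset tO'$. Thus $\epsilon$ is diagonalizable with positive integral eigenvalues on $\fm'/\fm'^j$ for every $j$. This means that $(R',I')$ is the completion of a cone with Euler derivation $\epsilon$.

Let $\fh=\prod\fh_k$ be the Lie algebra of derivations of $(R',I')$. The derivations of $(R,\widetilde\cI R)$ which kill $t$ form the module $\fh[[s]]$, and after inverting $s$ this module is $\fg\otimes_OR[1/s]$. Now take $M=(\fh/\fm'\fh)[[s]]$ and $N=\fg/\fm\fg$, with $\theta$ acting by the bracket. Then $N\subset M$, since $\fg$ lifts. So $\fh$ is generated in nonnegative degrees, and $\fh_k=0$ for $k<0$. Moreover reduction modulo $s$ is a surjection of Lie algebras $\rho:\fg\to\fh_0$. It kills $\fn$, since $t^{-1}\fn$ lifts.

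\medskip
{\bf Reductivity.} An element $\xi\in\fg$ acts $K[[s]]$-linearly on $\fp/\fp^2$. So its characteristic polynomial on $\fm/\fm^2$ equals that of $\rho(\xi)$ on $\fm'/\fm'^2$. Let $\mathfrak u\subset\fh_0$ be the Lie algebra of the unipotent radical of the group of the cone. Then $\rho^{-1}(\mathfrak u)$ is an ideal of $\fg$ acting nilpotently on $\fm/\fm^2$. By Engel's theorem it lies in $\fn$. Hence $\mathfrak u=0$, and $\widetilde y$ is reductive. So are the nearby points of its stratum, which lie on $y\times{\bf G}_m$. By Lemma \ref{le: slice}, $y$ is reductive. \qed

\subsection{Classes of reductive singularities}
We prove Proposition \ref{pr: ex}. In (1)--(5) every point is, up to a smooth factor, the vertex of a cone of the same kind or a smooth point. So it suffices to consider cones without a smooth factor.

(1) The algebra $\fg$ is spanned by derivations $x^a\partial_i$, with $a\neq0$. Write $i\preceq j$ if $x_j\partial_i\in\fg$. This is a preorder. Choose weights $n\leq w_i<2n$ which are constant on its equivalence classes and strictly increasing otherwise. Then $x^a\partial_i\in\fg$ has positive degree unless $x^a=x_j$ with $j$ equivalent to $i$, in which case the degree is zero. So $H^\circ$ is a product of general linear groups.

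(2) The linear factors of $f$ span all linear forms, and each derivation preserves the ideal of each factor. For the standard grading $\fg_{-1}=0$ and $H^\circ$ is a torus.

(3) By \cite{Sa} we can write $f=q(y)+g(x)$, of degree $\delta$, where $q$ is a nondegenerate quadratic form, the $y_i$ have weight $\delta/2$ and the $x_i$ have smaller weights. The partial derivatives $f_i$ form a regular sequence. So $\fg$ is generated by the Euler derivation and the $f_j\partial_i-f_i\partial_j$, which have degree $\delta-w_i-w_j\geq0$. Thus $H^\circ$ is the image of ${\bf G}_m\times SO(q)$.

(4) Let $v_1,\ldots,v_m$ be the primitive generators of the rays of the cone. Grade $A$ by $\sum v_i$. A derivation of torus weight $\mu$ has the form $\chi^\lambda\mapsto\langle\lambda,v\rangle\chi^{\lambda+\mu}$. Regularity along the $i$-th divisor means that $\langle\mu,v_i\rangle\geq0$, or that $\langle\mu,v_i\rangle=-1$ and $v\in Kv_i$. So at most one of these numbers is negative. Degree $-1$ would split off a factor $\bA^1$. In degree zero, either $\mu=0$ or the nonzero numbers are one $-1$ and one $1$. These derivations come from linear changes among Cox coordinates of equal class. So $H^\circ$ is a quotient of a product of general linear groups.

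(5) We may take $A=K[x]^\Gamma$ with the standard grading, where $\Gamma$ has no pseudo-reflections and no nonzero fixed vectors. Then $\fg$ consists of the invariant derivations of $K[x]$. So $\fg_{-1}=0$, and $H^\circ$ is a quotient of the centralizer of $\Gamma$, which is reductive.

(6) Homogeneous derivations of $K[X]/I$ lift to derivations of $(K[X],I)$ of the same degree. So there are none of negative degree, and the new $H^\circ$ is a quotient of the old one. \qed

\medskip
Part (1) of Corollary \ref{co: 1} is Theorem \ref{th: 2} applied to a Nagata compactification. Part (2) follows from Theorem \ref{th: 3} and Proposition \ref{pr: ex}(3),(6), since a hypersurface singularity which is a cone is weighted homogeneous.

\end{document}
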